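\documentclass{amsart}

\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{conjecture}{Conjecture}

\title{Gapped spin models for all abelian anyons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every non-degenerate quadratic form $q$ on a finite abelian group $A$, we construct a finite-range Hamiltonian of finite spins on the square lattice which has a spectral gap, $|A|$ locally indistinguishable ground states on the torus, and anyons with statistics $q$. The chiral semion and the other bosonic Laughlin theories are special cases. We deduce that the modular Walker--Wang states defined by bicharacters, among them the three-fermion state, are joined to a product state by gapped paths of finite-range Hamiltonians.
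\end{abstract}
\maketitle

\section{Introduction}
An \emph{abelian anyon theory} is a finite abelian group $A$ with a non-degenerate quadratic form $q\colon A\to\R/\Z$. It is a long-standing expectation that each of them occurs in a gapped two-dimensional system of finite spins with finite-range interactions. Proofs are available for two kinds of models. Commuting projectors realize the theories with a Lagrangian subgroup \cite{LW05,Ell22}, and free fermions coupled to a $\Z/2$ gauge field realize Kitaev's sixteen theories \cite{Kit06}. Already for the chiral semion of Kalmeyer and Laughlin \cite{KL}, the evidence for a gap is, as far as we know, only numerical \cite{Bau}. The general constructions leave an extensive degeneracy \cite{Ell23} or use infinite-dimensional sites \cite{Sop,Pen,XC,JST}.

In this paper we prove the expectation for all $(A,q)$, using a weight similar to that of Kashaev's 4d-TQFT \cite{Kas14}. His weight is the bicharacter $\omega^{km}$ of $\Z/N\Z$, and its symmetries are multiplication and convolution by a Gaussian. His normalized invariant of $\C P^2$ is a Gauss sum, so this finite local weight already carries chirality. Its identities, on the other hand, use only bilinearity, and they survive over other groups \cite{Kas15}. We extend such a weight from a finite group to $\R$, where Gaussians can decay, and then return to finite spins. We begin with the finite weight.

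Write $\e(t)=e^{2\pi i t}$. On the torus $(\Z/L\Z)^2$, let $x,y$ be the shifts $(xf)(n)=f(n+e_1)$ and $(yf)(n)=f(n+e_2)$, with inverses $\bar x,\bar y$. Cochains of degree $0$ or $2$ are functions, and cochains of degree $1$ are pairs of functions. We put
\begin{equation}\label{eq:beta}
\delta_0=\begin{pmatrix}x-1\\ y-1\end{pmatrix},\quad
\delta_1=(1-y,\ x-1),\quad
\beta=\begin{pmatrix}0&x\\-y&0\end{pmatrix}-\delta_1^Tw,\quad w=(y,\ 1).
\end{equation}
The first term of $\beta$ is the cup product. By Wall's theorem \cite{Wal}, there is an even non-degenerate symmetric integer matrix $K$ such that
\begin{equation}
A=\Z^r/K\Z^r,\qquad q(a)=\tfrac12a^TK^{-1}a.
\end{equation}
Choose an integer matrix $b$ with $b+b^T=K$, and let $c=K^{-1}bK^{-1}$. Let $E$ be the set of edges and $I=E\times\{1,\dots,r\}$. Thus $\Z^I$ is the group of $\Z^r$-valued 1-cochains, and we denote its basis by $1_i$. Define
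\begin{equation}
B=\beta\otimes c,\quad \tilde B=\beta^{-1}\otimes b,\quad \theta=B-B^T,\quad \Omega=\tilde B-\tilde B^T,
\end{equation}
and regard matrices as bilinear forms, $B(\xi,\eta)=\xi^TB\eta$. Let $\cB$ be the algebra spanned by unitaries $u(\xi)$, $\xi\in\Z^I$, with the relations
\begin{align}
u(\xi)u(\eta)&=\e(B(\xi,\eta))\,u(\xi+\eta),\label{eq:weight}\\
u(\Omega\lambda)&=\e\bigl(-\tfrac12B(\Omega\lambda,\Omega\lambda)-\tfrac12\tilde B(\lambda,\lambda)\bigr),\qquad\lambda\in\Z^I.\label{eq:gauss}
\end{align}
We will identify the Hilbert space $\cB$ with a system of one spin $\C^A$ per edge. The right multiplications $t(\xi)X=Xu(\xi)$ are then the string operators of $(A,q)$. Namely, $f\mapsto t(\delta_0f)$ is a representation of the group of $A$-valued functions, so it defines an $A$-valued charge at each face $n$. The operator $t(\xi)$ changes the charges by $\delta_1\xi$:
\begin{equation}\label{eq:charge}
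t(\delta_0f)\,t(\xi)=\e\bigl((\delta_1\xi)^TK^{-1}f\bigr)\,t(\xi)\,t(\delta_0f).
\end{equation}
If $t_1,t_2,t_3$ move a charge $a$ into a face across its bottom, right and top edges, then
\begin{equation}\label{eq:exchange}
t_1t_2^{-1}t_3=\e(q(a))\,t_3t_2^{-1}t_1,
\end{equation}
which is the lattice definition of exchange statistics \cite{LW03}. Let $P_n$ be the projection onto zero charge at $n$. The conditions $P_n=1$ leave an extensive degeneracy, and the problem is to remove it with a gap.

By a \emph{spin Hamiltonian} we mean a periodic finite-range interaction of finite-dimensional spins, independent of $L$, where $L$ runs through the large multiples of a fixed integer. A \emph{gapped path} is a continuous family of spin Hamiltonians with common spins, range and period, with simple ground states, and with a gap bounded below uniformly in $L$ and in the parameter.

\begin{theorem}\label{thm1}
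For every $(A,q)$, after adding a finite spin to each edge, there is a spin Hamiltonian $H^+$ whose terms commute with all $t(\xi)$, such that
\[
H=H^++\sum_n(1-P_n)
\]
has exactly $|A|$ ground states, with a gap above them bounded below uniformly in $L$. The compression to the ground space of any operator supported in a square of side $L/2$ is a scalar.
\end{theorem}

The second result concerns three dimensions. Let $\chi$ be a bicharacter of $A$ such that $\chi(a,a')\chi(a',a)$ is non-degenerate. Kashaev's $\omega^{km}$ with $N$ odd is an example. The Walker--Wang state \cite{WW} of $\chi$ has one spin $\C^A$ on each face of $(\Z/L\Z)^3$:
\begin{equation}\label{eq:ww}
\Psi_\chi=\sum_{\alpha\in C^1((\Z/L\Z)^3;A)}\ \prod_{\text{cubes}}\chi(\alpha\cup\delta\alpha)\ |\delta\alpha\rangle .
\end{equation}
Such states are prepared by quantum cellular automata \cite{HFH,Haa}. For the groups $\Z/p$ and for three fermions, these automata were recently proved not to be circuits \cite{Yan,KLH}. The conjectural classification of invertible phases \cite{Kap,FH} predicts that the states themselves are nevertheless trivial. For three fermions, a free fermion argument supports this \cite{FidH}.

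\begin{theorem}\label{thm2}
After adding finite spins in a product state, there is a gapped path whose ground state is $\Psi_\chi$ at one end and a product state at the other.
\end{theorem}

Several ingredients are known. The algebra $\cB$ is an invertible subalgebra in the sense of Haah \cite{Haa}, who treated $\Z/p$. Such algebras for the semion were found in \cite{Che}. The extension to $\R$ is a Heisenberg module \cite{Rie}, and its Gaussian state is a lowest Landau level, as in lattice Maxwell--Chern--Simons theory \cite{Pen,XC}. Theorem~\ref{thm2} follows the layer picture of \cite{JQ}. The main new step is to truncate the model together with its opposite. The pair is close to a product state, where a stability theorem of Yarotsky \cite{Yar} applies, and the gap of the pair passes to each half.

Section~\ref{sec:alg} establishes the properties of $\cB$. Sections~\ref{sec:real} and~\ref{sec:finite} construct $H^+$, Section~\ref{sec:proofs} derives the two theorems, and Section~\ref{sec:ex} lists examples.

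\section{The algebra of string operators}\label{sec:alg}
Below, ``near'' means within a distance independent of $L$. All local formulae are also independent of $L$.

\begin{proposition}\label{prop1}
We have $\cB=\operatorname{End}\cK$ with $\dim\cK=|A|^{L^2}$. There is a translation invariant identification of Hilbert spaces $\cB=\bigotimes_E\C^A$ in which the left and right multiplications by $u(1_i)$ are supported near $i$. Conversely, an operator on one edge is a polynomial in the left and right multiplications by nearby $u(1_i)^{\pm1}$.
\end{proposition}

We first record some matrix identities.

\begin{lemma}\label{lem1}
The matrices $\tilde B$ and $\Omega$ are integral and of finite range, and
\begin{gather}
\beta+\beta^T=\delta_1^T\delta_1,\qquad \beta\delta_0=\delta_1^T,\qquad \delta_0^T\beta=-\delta_1,\label{eq:id1}\\
\theta\Omega=1,\qquad \theta\delta_0=\delta_1^T\otimes K^{-1},\qquad
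\Omega=(1+\delta_0\delta_1\otimes b^TK^{-1})(\beta^{-1}\otimes K).\label{eq:id2}
\end{gather}
\end{lemma}
\begin{proof}
Transposition inverts $x$ and $y$. From
\[
\beta=\begin{pmatrix}1-y&x+\bar y-1\\-\bar xy&1-\bar x\end{pmatrix}
\]
one reads off \eqref{eq:id1} and $\det\beta=1$. Hence $\beta^{-1}$ is an integral Laurent polynomial matrix, $\beta^{-1}\delta_1^T=\delta_0$, $\delta_1\beta^{-1}=-\delta_0^T$, and $\beta^{-1}+\beta^{-T}=\delta_0\delta_0^T$. As $c+c^T=K^{-1}$, we get
\begin{equation}\label{eq:theta}
\theta=\beta\otimes K^{-1}-\delta_1^T\delta_1\otimes c^T,\qquad
\Omega=\beta^{-1}\otimes K-\delta_0\delta_0^T\otimes b^T .
\end{equation}
In $\theta\Omega$ the two cross terms are $\mp\delta_1^T\delta_0^T\otimes K^{-1}b^T$, and the last term vanishes because $\delta_1\delta_0=0$. The other two identities follow directly from \eqref{eq:theta}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop1}]
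By \eqref{eq:weight},
\begin{equation}\label{eq:comm}
u(\xi)u(\eta)=\e(\theta(\xi,\eta))\,u(\eta)u(\xi),
\end{equation}
so $u(\xi)$ is central exactly when $\xi\in\Omega\Z^I$. The matrix $\Omega^TB\Omega+\tilde B$ is symmetric, since it differs from its transpose by $\Omega^T+\Omega=0$. It is congruent to $\Omega^TB\Omega$ modulo $\Z$. Therefore \eqref{eq:gauss} is consistent with \eqref{eq:weight}. Thus $\cB$ is a twisted group algebra of $\Z^I/\Omega\Z^I$ with trivial center, that is, a full matrix algebra.

Taking integer parts componentwise, define
\begin{equation}
\rho(\xi)=\xi+\delta_0\lfloor b^TK^{-1}\delta_1\xi\rfloor .
\end{equation}
Since $\delta_1\rho(\xi)=\delta_1\xi$, this is a bijection of $\Z^I$, whose inverse is given by the opposite sign. For $\kappa\in K\Z^I$ we have $\rho(\xi+\kappa)=\rho(\xi)+\rho(\kappa)$, and $\rho(K\Z^I)=\Omega\Z^I$ by \eqref{eq:id2}. So $\rho$ induces a bijection $A^E\to\Z^I/\Omega\Z^I$. Fix representatives of $A$ in $\Z^r$, including $0$, and write $\hat a$ for the resulting lift of $a\in A^E$. The elements $|a\rangle=u(\rho(\hat a))$ are an orthonormal basis of $\cB$ for the normalized trace. This gives the identification and the dimension. Notice that $1\in\cB$ is the product vector $|0\rangle$.

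Write $\rho^{-1}(\rho(\hat a)+1_i)=\hat a'+\kappa$ with $\kappa\in K\Z^I$. Both $a'-a$ and $\kappa$ are supported near $i$ and depend only on the nearby values of $a$. By \eqref{eq:weight} and \eqref{eq:gauss}, multiplication by $u(1_i)$ on either side sends $|a\rangle$ to $|a'\rangle$ times a phase which also depends only on those values.

Conversely, conjugation by $u(1_i)$ multiplies $u(\eta)$ by $\e((\theta\eta)_i)$, so it measures the $i$-th component of the fractional part $\{\theta\eta\}$. Since $\eta\equiv\Omega\{\theta\eta\}$ modulo $\Omega\Z^I$, the label of $u(\eta)$ is $\rho^{-1}(\Omega\{\theta\eta\})$ modulo $K$. This expresses the diagonal operators on an edge in the required way. Changing $a$ on one edge changes $\rho(\hat a)$ by a nearby cochain $\zeta$. It is therefore effected by $u(\zeta)$ and a phase, where $\zeta$ and the phase are determined by nearby diagonal operators.
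\end{proof}

\begin{lemma}\label{lem2}
The map $f\mapsto u(\delta_0f)$ is a representation of the group of $A$-valued functions, and its invariant subspace in $\cK$ has dimension $|A|$. The relations \eqref{eq:charge} and \eqref{eq:exchange} hold.
\end{lemma}
\begin{proof}
By \eqref{eq:id1}, $B$ vanishes on pairs of coboundaries, so the map is multiplicative. We have $\delta_0Kf=\Omega\lambda$ with $\lambda=\delta_1^Tf$, and $\tilde B(\lambda,\lambda)=0$. Hence $u(\delta_0Kf)=1$. If $f$ is constant modulo $K$, then $u(\delta_0f)=1$. Otherwise $\theta\delta_0f$ is not integral, and $u(\delta_0f)$ is traceless. Averaging over $f$ gives the dimension $|A|^{L^2}/|A|^{L^2-1}=|A|$.

Relation \eqref{eq:charge} follows from \eqref{eq:comm} and \eqref{eq:id2}. In \eqref{eq:exchange}, $t_j=t(a\xi_j)$, where $\xi_j$ is the scalar cochain on the corresponding edge whose coboundary is $1$ on the face. The form $\beta-\beta^T$ takes the values $1,1,-1$ on $(\xi_1,\xi_2)$, $(\xi_2,\xi_3)$, $(\xi_3,\xi_1)$. By \eqref{eq:comm}, the exponent in \eqref{eq:exchange} is their sum times $a^Tca=q(a)$.
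\end{proof}

\section{Extension of the weight to real arguments}\label{sec:real}
We add a variable $s_i\in[0,1)$ for every $i\in I$. Let $\cD$ be the space of Hilbert--Schmidt operators on $\cK\otimes L^2([0,1)^I)$. In terms of $\cB$-valued kernels $X(s,s')$,
\begin{equation}\label{eq:D}
\cD=\bigotimes_E\C^A\otimes\bigotimes_IL^2[0,1)\otimes\bigotimes_IL^2[0,1).
\end{equation}
Unless stated otherwise, supports refer to this decomposition. The constant kernel $\Phi_0=1$ is a product vector.

A \emph{circuit} consists of finitely many periodic layers of local unitary gates, with disjoint supports in each layer. Its \emph{spread} is the sum over the layers of the largest diameter of a gate. We will divide the torus into $\ell\times\ell$ blocks $z$, and write $|z-z'|$ for the maximum distance in the lattice of blocks.

\begin{proposition}\label{prop2}
For every $\varepsilon>0$ there are a block size $\ell$, a circuit $C$ of spread less than $\ell$, and projections $h^\pm_z$ on $\cD$ with the following properties, where $\Phi=C\Phi_0$.
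\begin{enumerate}
\item They are independent of $L$ and covariant under translations of blocks.
\item $h_z^+$ is a left multiplication and $h_z^-$ is a right multiplication. Both are supported within distance $1$ of $z$, and $\langle h_z^\pm\rangle_\Phi\le\varepsilon$.
\item Every projection $O$ supported within distance $1$ of $z$ satisfies
\begin{equation}\label{eq:dom}
O\le4\sum_{|z'-z|\le3}(h^+_{z'}+h^-_{z'})+2\langle O\rangle_\Phi+\varepsilon .
\end{equation}
\end{enumerate}
\end{proposition}

For the proof we give a second description of $\cD$, by oscillators.

\subsection{Oscillators}
Extend a function $F\colon[0,1)^I\to\cK$ to $\R^I$ by
\begin{equation}
F(s+\xi)=\e(-B(\xi,s))\,u(\xi)F(s),\qquad\xi\in\Z^I,
\end{equation}
which is consistent by \eqref{eq:weight}. By bilinearity, this condition is preserved by the unitaries
\begin{equation}
(U(v)F)(s)=\e(B(s,v))\,F(s+v),\qquad v\in\R^I,
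\end{equation}
and they satisfy \eqref{eq:weight} with real arguments:
\begin{equation}
U(v)U(v')=\e(B(v,v'))\,U(v+v').
\end{equation}
The operators $W(v)=\e(\frac12B(v,v))U(v)$ then satisfy the Weyl relations
\[
W(v)W(v')=\e(\tfrac12\theta(v,v'))\,W(v+v').
\]
On $L^2(\R^I)$, let $v_i$ denote the coordinates and $p_i=(2\pi i)^{-1}\partial/\partial v_i$ the momenta.

\begin{lemma}\label{lem3}
A multiple of $\psi\mapsto\int\psi(v)W(v)\,dv$ is a unitary map of $L^2(\R^I)$ onto $\cD$. An operator on one oscillator corresponds to an operator on nearby factors of \eqref{eq:D}, and conversely. The normalized Gaussian $\psi_0\propto\exp(-\pi|v|^2)$ corresponds to the image of $\Phi_0$ under a circuit.
\end{lemma}
\begin{proof}
For $0<t<1$, the operator $U(t1_i)$ is the rotation of $s_i$ by $t$, followed by a phase depending on nearby $s_j$, and by $u(1_i)$ on the set $s_i\ge1-t$. So it is supported near $i$.

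For integral $\xi$ we have $U(\xi)=\e(\theta(s,\xi))u(\xi)$. In particular, $U(\Omega1_i)$ is a scalar multiple of $\e(s_i)$. Hence the von Neumann algebra generated by the $U(v)$ with $v$ supported near $i$ contains all bounded functions of $s_i$. After enlarging the neighborhood, it also contains $u(1_i)$ and the rotations of $s_i$, and so all operators on $L^2[0,1)$ in the variable $s_i$.

It follows that $W$ is irreducible. Since $\theta$ is non-degenerate, the first assertion is the Stone--von Neumann theorem together with the Plancherel formula for the Weyl transform \cite[Chapter~1]{Fol}. The left and right multiplications by $W(v')$ become $\e(-v'\cdot p^+)$ and $\e(-v'\cdot p^-)$, where
\begin{equation}\label{eq:ppm}
p^\pm=p\mp\tfrac12\theta v,\qquad p=\tfrac12(p^++p^-),\qquad v=\Omega(p^--p^+).
\end{equation}
These substitutions have finite range. Together with the two preceding paragraphs and Proposition~\ref{prop1}, this proves the second assertion.

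The indicator function of $[0,1)^I$ corresponds to the kernel
\[
X(s,s')=\e\bigl(\tfrac12B(v,v)+B(s,v)-B(\xi,s')\bigr)\,u(\xi),
\]
where $\xi_i=1$ if $s_i'<s_i$, $\xi_i=0$ otherwise, and $v=s'-s+\xi$. It is obtained from $\Phi_0$ by the left multiplications by $u(1_i)$ controlled by $\xi_i$, followed by local phases. To reach $\psi_0$ it remains to apply one unitary to each oscillator.
\end{proof}

\subsection{A Gaussian which splits}
By \eqref{eq:ppm}, every complex linear combination $\mathsf a$ of the $p_i$ and $v_i$ is uniquely a sum $\mathsf a^++\mathsf a^-$, where $\mathsf a^\pm$ is a combination of the $p_i^\pm$. Put $g=2^{-1/2}(\theta^T\theta)^{1/4}$ and
\begin{equation}\label{eq:V}
V_\infty=\e(\tfrac12v\cdot gv)\ \e(\tfrac12p\cdot g^{-1}p)\ \e(\tfrac12v\cdot gv).
\end{equation}
The factors are multiplication and convolution by Gaussians, the real counterparts of the operators $T$ and $S$ of \cite{Kas14}.

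\begin{lemma}\label{lem4}
If $\mathsf a$ annihilates $V_\infty\psi_0$, then so do $\mathsf a^+$ and $\mathsf a^-$.
\end{lemma}
\begin{proof}
On functions proportional to $\e(\frac12v\cdot\tau v)$, the outer factors of \eqref{eq:V} act by $\tau\mapsto\tau+g$, and the middle one acts by $\tau^{-1}\mapsto\tau^{-1}-g^{-1}$. From $\tau=i$ we obtain successively $i+g$, $-g+ig^2$ and $ig^2$. So the annihilators of $V_\infty\psi_0$ are spanned by the components of
\[
p-ig^2v=J_+p^++J_-p^-,\qquad J_\pm=\tfrac12\pm ig^2\Omega .
\]
As $4g^4=-\theta^2$, the matrices $J_\pm$ are complementary idempotents. Applying them, we find that the components of $J_+p^+$ and of $J_-p^-$ are annihilators as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop2}]
The norms of $\theta$ and $\Omega$ are bounded uniformly in $L$, so the spectrum of $\theta^T\theta$ lies in a fixed compact subinterval of $(0,\infty)$. Hence $g$ and $g^{-1}$ are approximated in norm by real polynomials of degree $m$ in $\theta^T\theta$, with error $O(\mu^m)$ for a fixed $\mu<1$. Let $V$ be given by \eqref{eq:V} with these polynomials.

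Each factor of $V$ is a product of commuting gates on one or two oscillators at distance $O(m)$. By Lemma~\ref{lem3}, we have $\Phi:=V\psi_0=C\Phi_0$ for a circuit $C$ whose period and spread are bounded by a polynomial in $m$. We choose $\ell$, also polynomially bounded, to be a multiple of the period and to exceed the spread and all the ranges, of order $O(m)$, which occur below.

Put $\mathsf a_i=\sqrt\pi\,V(p_i-iv_i)V^*$. These are canonical annihilation operators with vacuum $\Phi$. The coefficients of $V^*\mathsf a_i^\pm V$ are rows of fixed polynomial expressions in $\theta$, $\Omega$ and the two approximating matrices. If $V$ is replaced by $V_\infty$, this operator kills $\psi_0$ by Lemma~\ref{lem4}. Therefore
\begin{equation}\label{eq:small}
\|\mathsf a_i^\pm\Phi\|=O(\mu^m)
\end{equation}
uniformly in $i$ and $L$.

Let $N_z^\pm$ be the self-adjoint operator of the closed form $\sum_{i\in z}\|\mathsf a_i^\pm\psi\|^2$, taken on its maximal domain. Let $h_z^\pm$ be its spectral projection for $(\mu^m,\infty)$. The operator $N_z^+$ is affiliated with the algebra of left multiplications by $W(v)$ with $v$ supported within $O(m)$ of $z$, and likewise $N_z^-$ with right multiplications. By \eqref{eq:small} and Markov's inequality,
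\[
\langle h_z^\pm\rangle_\Phi=O(\ell^2\mu^m).
\]
This gives (1) and (2) for large $m$.

For (3), we use twice the inequality
\begin{equation}\label{eq:twoproj}
O\le2POP+2(1-P),
\end{equation}
valid for any two projections. Let $o_z$ be the projection onto the non-zero eigenvalues of the number operator $\sum_{i\in z}\mathsf a_i^*\mathsf a_i$. The projections $h_z^+$ and $h_z^-$ commute. For a unit vector $\psi$ annihilated by both,
\[
\|o_z\psi\|^2\le\sum_{i\in z}\|(\mathsf a_i^++\mathsf a_i^-)\psi\|^2\le4\mu^m .
\]
So \eqref{eq:twoproj} gives
\begin{equation}\label{eq:oz}
o_z\le8\mu^m+2(h_z^++h_z^-).
\end{equation}
Now let $O$ be as in (3). By Lemma~\ref{lem3}, $V^*OV$ acts only on the oscillators within distance $3$ of $z$. For $P=\prod_{|z'-z|\le3}(1-o_{z'})$, the operator $V^*PV$ projects these oscillators onto their vacuum, so $POP=\langle O\rangle_\Phi P$. Hence
\[
O\le2\langle O\rangle_\Phi+2\sum_{|z'-z|\le3}o_{z'},
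\]
and \eqref{eq:oz} gives \eqref{eq:dom} for large $m$.
\end{proof}

\section{Return to finite spins}\label{sec:finite}
Choose increasing subspaces $\C^d\subset L^2[0,1)$ which contain the constants and have dense union, and put $\cQ=\bigotimes_I\C^d$. The truncation of \eqref{eq:D} is the finite spin system
\begin{equation}\label{eq:Dd}
\cD_d=\cB\otimes\cQ\otimes\cQ=(\cK\otimes\cQ)\otimes(\cK^*\otimes\cQ).
\end{equation}
Let $\nu_z$ be the projection, on the block $z$, onto the orthogonal complement of the corresponding factor of $\Phi_0$.

\begin{proposition}\label{prop3}
For some $d$ and $\ell$ there are spin Hamiltonians $H^+$ and $H^-$, whose terms act on the first and on the second bracket of \eqref{eq:Dd} respectively, and a gapped path from $H^++H^-$ to $\sum_z\nu_z$.
\end{proposition}

We use the following theorem of Yarotsky \cite[Theorems~1 and~2]{Yar}. Fix a lattice dimension, a finite set $\Lambda_0$ of sites, and $\alpha\in(0,1)$. There is a number $\varepsilon_0>0$, depending only on these data, with the following property. Let each site carry a Hilbert space, possibly infinite-dimensional, with a distinguished unit vector. Let $G_z\ge0$ be the translates of a possibly unbounded operator on $\Lambda_0$ which is diagonal in a product basis containing the distinguished product vector, vanishes on that vector, and is at least $1$ on its orthogonal complement. Let $\phi_z,\phi'_z$ be the translates of symmetric forms on $\Lambda_0$ such that
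\begin{equation}\label{eq:yar}
-\alpha G_z\le\phi_z\le\alpha G_z,\qquad\|\phi_z'\|\le\varepsilon_0 .
\end{equation}
Then $\sum_z(G_z+\phi_z+\phi_z')$ has a simple ground state on large tori, with a gap bounded below independently of the torus.

For finite spins, after decreasing $\varepsilon_0$, the bound on the gap and the required size of the torus can be chosen the same for all models. Otherwise, for each $j\ge1$ there would be a model with $\|\phi'_z\|\le2^{-j}\varepsilon_0$ whose two lowest eigenvalues differ by less than $1/j$ on a torus of side at least $j$. The decoupled sum of these models, on the infinite tensor product of their site spaces, would satisfy \eqref{eq:yar} and contradict the theorem.

\begin{lemma}\label{lem5}
There are absolute constants $\varepsilon_1,\gamma>0$ such that the following holds on large two-dimensional tori. Let $k_z$ be translates of an operator on $\cD_d$, with $k_z$ supported within distance $2$ of $z$, and suppose that
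\begin{equation}\label{eq:hyp}
0\le k_z\le2,\qquad\langle k_z\rangle_{\Phi_0}\le\varepsilon_1,\qquad
\nu_z\le4\sum_{|z'-z|\le3}k_{z'}+\varepsilon_1 .
\end{equation}
Then $\sum_zk_z$ has a simple ground state and a gap at least $\gamma$.
\end{lemma}
\begin{proof}
Assume $\varepsilon_1\le1$. The operator $m_z=4\sum_{|z'-z|\le3}k_{z'}$ is supported on the $121$ blocks within distance $5$ of $z$, and $0\le m_z\le392$. Let $1-G_z$ be the projection onto $\Phi_0$ on these blocks. Then $\|m_z(1-G_z)\|^2\le392\cdot196\,\varepsilon_1$. So $m_z$ differs by $O(\sqrt{\varepsilon_1})$ in norm from $m_z'=G_z(m_z+\varepsilon_1)G_z$, and $m_z'\ge G_z\nu_zG_z=\nu_z$. The operators
\[
m_z''=m_z'-\nu_z+\frac1{121}\sum_{|z'-z|\le5}\nu_{z'}
\]
have the same sum as the $m'_z$, and they satisfy $G_z/121\le m_z''\le394\,G_z$. Therefore $\frac{196}{394}\sum_zk_z$ is of Yarotsky's form, with
\[
\phi_z=\frac{m_z''}{394}-G_z,\qquad \phi_z'=\frac{m_z-m_z'}{394},\qquad\alpha=1-\frac1{121\cdot394}.
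\]
Condition \eqref{eq:yar} holds once $\varepsilon_1$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop3}]
Apply Proposition~\ref{prop2} with $\varepsilon=\varepsilon_1/4$. Let $\Pi$ denote the truncating projection on any set of sites. For each gate $Y$ of $C$, let $Y_d$ be a unitary polar factor of $\Pi Y\Pi$ on the range of $\Pi$, extended by the identity. As $d\to\infty$, we have $\Pi Y\Pi\to Y$ and $|\Pi Y\Pi|\to1$ strongly, so $Y_d\to Y$ strongly.

The gates $Y_d$ form a circuit $C_d$ which preserves $\cD_d$. The density matrix of $\Phi_d=C_d\Phi_0$ on the nine blocks around $z$ is determined by a finite set of gates independent of $L$. It therefore converges in trace norm to that of $\Phi$. Fix $d$ so that the distance is at most $\varepsilon$, and define on $\cD_d$
\begin{equation}
H^\pm=\sum_z\Pi h_z^\pm\Pi,\qquad k_z=C_d^*\,\Pi(h_z^++h_z^-)\Pi\,C_d .
\end{equation}
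Since $\Pi$ acts separately on the variables $s$ and $s'$, the terms of $H^\pm$ act on the respective brackets of \eqref{eq:Dd}.

We check \eqref{eq:hyp}. The first condition is clear, and $\langle k_z\rangle_{\Phi_0}\le4\varepsilon$. Extend $C_d\nu_zC_d^*$ by zero to a projection $O$ on the nine untruncated blocks around $z$. Then $\langle O\rangle_{\Phi_d}=0$, so $\langle O\rangle_\Phi\le\varepsilon$. Compressing \eqref{eq:dom} to $\cD_d$ and conjugating by $C_d$ gives the last condition.

The conditions \eqref{eq:hyp} are convex, and they also hold for $\nu_z$ in place of $k_z$. By Lemma~\ref{lem5}, the segment from $\sum_zk_z$ to $\sum_z\nu_z$ is a gapped path. Finally, $H^++H^-$ is joined to $\sum_zk_z$ by deforming the gates of $C_d$ to the identity, which does not change the spectrum.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}
\subsection{Two dimensions}
The spectrum of $H^++H^-$ is the sum of the spectra on the two brackets of \eqref{eq:Dd}. So, by Proposition~\ref{prop3}, $H^+$ has a simple ground state on $\cK\otimes\cQ$, with a uniform gap.

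The spin system of Theorem~\ref{thm1} is $\cB\otimes\cQ=(\cK\otimes\cQ)\otimes\cK^*$. The operators $t(\xi)$, and hence the commuting local projections $P_n$, act on the last factor. By Lemma~\ref{lem2}, $H$ has exactly $|A|$ ground states. Its gap is at least the smaller of $1$ and the gap of $H^+$.

Given a square of side $L/2$, take scalar cocycles $\zeta_1,\zeta_2$ dual to a vertical and a horizontal circle far from it. The operators $t(a\zeta_j)$ commute with $H$ and with all operators in the square. By \eqref{eq:theta},
\[
\theta(a\zeta_1,a'\zeta_1)=0,\qquad\theta(a\zeta_1,a'\zeta_2)=\pm a^TK^{-1}a' .
\]
Thus the $t(a'\zeta_2)$ carry a common eigenvector of the $t(a\zeta_1)$ to $|A|$ mutually orthogonal vectors. Hence these operators act irreducibly on the ground space, and Schur's lemma completes the proof of Theorem~\ref{thm1}.\qed

\begin{remark}
By \eqref{eq:charge}, an open string turns a ground state of $H$ into an exact eigenstate with charges $a$ and $-a$ at its ends. The term $H^+$ adds no topological order of its own, in the sense that it is invertible: by Proposition~\ref{prop3}, its stack with $H^-$ is in the trivial phase.
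\end{remark}

\subsection{Three dimensions}
Define $q$ by $\e(q(a))=\chi(a,a)^{-1}$ and choose $K$ for it. Choose a rational matrix $c$ with $\e(a^Tca')=\chi(a,a')^{-1}$. The quadratic form $a^Tca-\frac12a^TK^{-1}a$ has integer values, so after changing $c$ by an integer matrix we have $c+c^T=K^{-1}$. The matrices $Kc$ and $cK$ are integral, and we take $b=KcK$.

Now $\theta K$ is integral, so $K\Z^I\subset\Omega\Z^I$. The two lattices have the same index and hence coincide. The weight $\e(B)$ descends to $A^E$, and we may replace \eqref{eq:gauss} by $u(K\lambda)=1$ and $\rho$ by the identity. Everything proved so far remains valid with the same proofs, and the basis of $\cB$ consists of the $u(\eta)$, $\eta\in A^E$.

A cochain $\alpha$ in \eqref{eq:ww} consists of 1-cochains $\xi_j$ in the horizontal layers $j\in\Z/L\Z$ and 0-cochains $f_j$ on the vertical edges from layer $j$ to layer $j+1$. The values of $\delta\alpha$ on the horizontal and vertical faces are
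\[
F_j=\delta_1\xi_j,\qquad\eta_j=\delta_0f_j+\xi_j-\xi_{j+1}.
\]
Pair the coefficients by $c$, and write $\langle f,F\rangle=\sum_nf(n)^TcF(n)$. The cubical cup product and \eqref{eq:beta} give
\begin{equation}\label{eq:cup}
\sum_{\text{cubes}}\alpha\cup\delta\alpha=\sum_j\bigl(B(\xi_j,\eta_j)+\langle F_j,w\eta_j\rangle+\langle f_j,F_{j+1}\rangle\bigr).
\end{equation}
By \eqref{eq:id1}, $B(\delta_0f,\eta)=-\langle f,\delta_1\eta\rangle$. Using $\delta_1\eta_j=F_j-F_{j+1}$, we obtain
\begin{multline}\label{eq:layer}
u(\xi_{j+1})^{-1}u(\delta_0f_j)u(\xi_j)=\e\bigl(B(\delta_0f_j,\xi_j)-B(\xi_{j+1},\eta_j)\bigr)\,u(\eta_j)\\
=\e\bigl(B(\eta_j,\eta_j)-B(\xi_j,\eta_j)-\langle f_j,F_{j+1}\rangle\bigr)\,u(\eta_j).
\end{multline}
Identify the vertical faces above each layer with a copy of $\cB$. By \eqref{eq:cup} and \eqref{eq:layer}, the circuit of local phases $\e\bigl(\sum_jB(\eta_j,\eta_j)+\sum_j\langle F_j,w\eta_j\rangle\bigr)$ carries $\Psi_\chi$ to
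\[
\sum_\xi\bigotimes_j\Bigl(u(\xi_{j+1})^{-1}Pu(\xi_j)\otimes|F_j\rangle\Bigr),\qquad P=\sum_fu(\delta_0f).
\]
In each term, $F_j(n)$ is the charge at $n$ in the $j$-th copy of $\cB$, by \eqref{eq:charge}. Commuting local gates which subtract this charge put all horizontal faces into the state $|0\rangle$. We keep them there by on-site terms. What remains is
\[
\Psi=\sum_\xi\bigotimes_ju(\xi_{j+1})^{-1}Pu(\xi_j).
\]
It is non-zero, because the coefficient of $|0\rangle$ in $\Psi_\chi$ is positive.

For every $\zeta$ and $j$, the vector $\Psi$ is invariant under right multiplication by $u(\zeta)$ in copy $j$ combined with left multiplication by $u(\zeta)^{-1}$ in copy $j-1$. This is seen by shifting $\xi_j$. The same conditions with both multiplications in copy $j$ characterize the multiples of $\bigotimes_j1$.

Enlarge each copy of $\cB$ to $\cD_d$, with the new spins in the same state as in $\Phi_0$. Let $\mathcal T$ be the unitary which moves the first bracket of \eqref{eq:Dd} from copy $j$ to copy $j-1$, for all $j$. By the last paragraph, our state is a multiple of $\mathcal T\bigotimes_j\Phi_0$. By Proposition~\ref{prop1}, conjugation by $\mathcal T$ takes spin Hamiltonians to spin Hamiltonians.

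Let $H(\tau)$, $0\le\tau\le1$, be the sum over all copies of the path of Proposition~\ref{prop3}. It is a gapped path, and
\[
H(0)=\sum_j(H_j^++H_j^-)=\mathcal TH(0)\mathcal T^* .
\]
We follow $\mathcal TH(\tau)\mathcal T^*$ from $\tau=1$ to $\tau=0$, and then $H(\tau)$ from $\tau=0$ to $\tau=1$. The ground state goes from $\mathcal T\bigotimes_j\Phi_0$ to the product state $\bigotimes_j\Phi_0$. Deforming to the identity the two circuits used above completes the proof of Theorem~\ref{thm2}.\qed

\begin{remark}
Theorem~\ref{thm2} does not assert that a circuit prepares $\Psi_\chi$ exactly. We do not know whether one does.
\end{remark}

\section{Examples}\label{sec:ex}
Table~\ref{tab} lists some theories covered by Theorem~\ref{thm1}, with their Gauss sums $|A|^{-1/2}\sum_a\e(q(a))$. The symbols $A_2$ and $D_4$ denote Cartan matrices.
\begin{table}[h]
\[
\begin{array}{|c|c|c|c|}
\hline
K&A&q(a)&\text{Gauss sum}\\
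\hline\hline
(2)&\Z/2&a^2/4&\e(1/8)\\
\hline
(2m),\ m>1&\Z/2m&a^2/4m&\e(1/8)\\
\hline
A_2&\Z/3&a^2/3&i\\
\hline
\left(\begin{smallmatrix}2&1\\1&-2\end{smallmatrix}\right)&\Z/5&a^2/5&1\\
\hline
D_4&(\Z/2)^2&(a_1^2+a_1a_2+a_2^2)/2&-1\\
\hline
\end{array}
\]
\caption{}\label{tab}
\end{table}

The first two rows are the chiral semion and the other bosonic Laughlin theories. The next two have the Gauss sums of \cite{Kas14} for $\omega=\e(1/3)$ and $\omega=\e(1/5)$, and the last is the three-fermion theory. Theorem~\ref{thm2} applies to the last three rows. None of the five has a Lagrangian subgroup, since this would require $|A|$ to be a square and the Gauss sum to be $1$.

We have not estimated the dimension of the spins, nor computed the energy current along an edge. By Milgram's formula, the Gauss sum equals $\e(\sigma/8)$, where $\sigma$ is the signature of $K$. The model depends on $K$ itself, which suggests the following refinement.

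\begin{conjecture}
Up to the choice of orientation, the chiral central charge of $H$, as defined in \cite{Kit06}, equals the signature of $K$. In particular, the Cartan matrix of $E_8$ gives the $E_8$ phase.
\end{conjecture}

\end{document}
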